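\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\y}{\mathsf{y}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\hm}{\operatorname{hm}}
\newcommand{\eps}{\varepsilon}

\title{The cutoff profile for random walk\\ on the two-dimensional lamplighter graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
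\maketitle

\begin{abstract}
Let $X^\diamond$ be the lamplighter chain driven by lazy random walk on the torus $\Z_n^2$. Peres and Revelle showed that its total variation mixing time is asymptotic to the cover time of the torus. We determine the cutoff window and the limit profile. At time $\frac4\pi n^2\log n\,(2\log n-2\log\log n+z)$ the distance to equilibrium converges to $1-\E\exp(-ce^{-z}Z)$, where $Z$ is the mass of the critical Gaussian multiplicative chaos on the unit torus. The second-order term is twice that of the cover time, so the chain mixes a diverging number of windows before the torus is covered. We show that the lamps can be told apart from fair coins when, and only when, the unvisited set has a cluster of more than about $(2/\h)\log n$ points, where $\h$ is a specific relative entropy. The main ingredient is a sharp tail estimate for the sizes of these clusters.
\end{abstract}

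\section{Introduction}

A state of the lamplighter chain $X^\diamond$ on $\Z_2\wr\Z_n^2$ is a pair $(f,x)$, where $f\colon\Z_n^2\to\{0,1\}$ records the lamps and $x\in\Z_n^2$ is the position of the lamplighter. In one step the lamplighter stays put with probability $1/2$ and otherwise moves to a uniform neighbor. The lamps at the old and the new position are then replaced by independent fair bits. The stationary law is uniform. We write $d_n(t)$ for the total variation distance between this law and that of $X^\diamond(t)$. It does not depend on the initial state.

If all lamps are initially $0$, then at time $t\ge1$ they are $0$ on the unvisited set and are fair bits elsewhere. To compute $d_n(t)$ is therefore to decide how well the unvisited set can be detected under this noise.

\subsection{Main Results}

Let $\Phi$ be the zero-average Gaussian free field on the unit torus, with covariance
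\[
\sum_{q\in\Z^2\setminus\{0\}}\frac{e^{2\pi iq\cdot u}}{2\pi|q|^2}=-\log|u|+\omega+o(1)\qquad(u\to0).
\]
Let $\vartheta$ be a smooth radial probability density supported in the unit disc. Let $\Phi_\eps$ be the convolution of $\Phi$ with $\eps^{-2}\vartheta(\cdot/\eps)$, and let $\sigma_\eps^2$ be its variance. The mass of the critical chaos is
\begin{equation}\label{eq:Z}
Z=\lim_{\eps\to0}\int(2\sigma_\eps^2+\Phi_\eps(u))\,e^{-2\Phi_\eps(u)-2\sigma_\eps^2}\,du .
\end{equation}
The limit exists in probability \cite[Theorem 5.4]{JSW}, and $0<Z<\infty$ almost surely \cite{DRSV,Lac}. Let $a$ be $\pi/2$ times the potential kernel of simple random walk on $\Z^2$, so that $a(x)=\log|x|+c_0+O(|x|^{-2})$. Put
\[
\kappa=e^{2(c_0+\omega)},\qquad t_n(z)=\Big\lfloor\frac4\pi n^2\log n\,\big(2\log n-2\log\log n+z\big)\Big\rfloor .
\]

\begin{theorem}\label{thm:main}
There is a constant $\h\in(0,\log2]$ such that for every real $z$,
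\[
\lim_{n\to\infty}d_n(t_n(z))=1-\E\exp\big(-\tfrac12\h\kappa\,e^{-z}Z\big).
\]
In particular, for every $\epsilon\in(0,1)$ there is a constant $c(\epsilon)$ such that the $\epsilon$-total variation mixing time equals $\frac8\pi n^2\log n\,(\log n-\log\log n+c(\epsilon)+o(1))$.
\end{theorem}

For comparison, the torus is covered at $z=(1+o(1))\log\log n$ \cite{Abe}.

The constant $\h$ is the information that the lamps carry per unvisited point. For a finite nonempty $A\subset\Z^2$ with harmonic measure from infinity $\hm_A$, let $\cp(A)=\sum_{x'}\hm_A(x')a(x-x')$, which is the same for all $x\in A$. There is a unique measure $\nu_r$ on the nonempty subsets of $[0,2^r)^2\cap\Z^2$ such that, for all such subsets $A$,
\begin{equation}\label{eq:nu}
\nu_r\{A':A'\supset A\}=e^{-2\cp(A)}
\end{equation}
(see Section \ref{sec:small}). It describes the vacant set of the two-dimensional random interlacements of \cite{CPV} at the critical level. Let $A_r$ have law proportional to $\nu_r$, and let $f_r$ be $0$ on $A_r$ and fair bits on the rest of the square. We show that
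\begin{equation}\label{eq:h}
\h=\lim_{r\to\infty}\h_r,\qquad \h_r=\frac{\text{relative entropy of $f_r$ with respect to fair bits}}{\E|A_r|}.
\end{equation}
We do not have a closed form for this limit.

Theorem \ref{thm:main} rests on a description of the largest clusters of unvisited points.

\begin{theorem}\label{thm:cluster}
Let $N_n(z)$ be the largest number of points in a disc of radius $\sqrt n$ which lazy random walk on $\Z_n^2$ has not visited by time $t_n(z)$. For every $\lambda>0$,
\[
\lim_{n\to\infty}\p[N_n(z)<\lambda\log n]=\E\exp(-\kappa e^{-z}Z/\lambda).
\]
\end{theorem}

The two theorems are related as follows. Naming the location of a cluster costs $2\log n$ units of entropy. A cluster of $N$ points is very sparse, but we show that it yields $(\h+o(1))N$ units of log-likelihood after the description of its shape has been paid for. So it is visible precisely when $\h N>2\log n$. The frequency of clusters with at least $N$ points is proportional to $1/N$. The last visible cluster thus disappears while about $\log n$ clusters remain, which accounts for the extra $\log\log n$.

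The $1/N$ law, with its exact constant, is Proposition \ref{prop:llt}. Seen from an unvisited point, the local time at distance $e^\rho$ is described by a Brownian bridge in $\rho$, and $\log N$ is roughly twice the depth of its minimum. This gives the law of $\log N$ on long intervals. Adding a few excursions at a scale just above that of the minimum thins the cluster by a deterministic factor, and this lets us pass to short intervals.

\subsection{Previous Work}

Mixing of lamplighter chains was first studied in \cite{HJ}. Peres and Revelle \cite{PR} related it to hitting and cover times. Using the work of Dembo, Peres, Rosen and Zeitouni \cite{DPRZ04,DPRZ06}, they proved cutoff over $\Z_n^2$ at $(1+o(1))\frac8\pi n^2(\log n)^2$. To our knowledge, neither the second-order term nor the window was known. The order of the uniform mixing time is studied in \cite{PR,GT} and by Komj\'athy, Miller and Peres \cite{KMP}, whose analysis of the decay of the unvisited set was our starting point. Over $\Z_n^d$ with $d\ge3$ there is cutoff at half the cover time \cite{MP}. Thin tori and fractals are treated in \cite{DDMP,DKN}.

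Much more is known about the cover time itself. Its second-order term was found in \cite{BK,Abe}, tightness on the sphere in \cite{BRZ20}, and the limit law for wired domains in \cite{LS}. Recently Zhou \cite{Zhou} obtained the limit law for $\Z_n^2$, a Gumbel law with a random shift given by the critical chaos, and Dembo, Rosen and Zeitouni \cite{DRZ} obtained the limit law for Brownian motion on the torus. These results concern a later time than ours, and we do not use them.

Several of our tools are borrowed. The description of annulus crossings by a branching process and a Bessel process comes from \cite{BK,BRZ19}. The isomorphism theorem \cite{EKMRS} was brought to cover times in \cite{DLP} and is central to \cite{LS}. Bounding the distance to equilibrium through the overlap of two independent unvisited sets is the method of \cite{MP}, and our measure $q$ in Section \ref{sec:upper} is modeled on universal coding \cite{Sht}. Relatives of the $1/N$ law appear for branching Brownian motion in \cite{CHL} and for critical chaos in \cite{Wong}.

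\subsection{Outline}

Section \ref{sec:main} deduces Theorem \ref{thm:main} from a stronger form of Theorem \ref{thm:cluster}. Section \ref{sec:disc} contains the estimates for the unvisited set in a disc. Section \ref{sec:torus} transfers them to the torus. Throughout, $c$ and $C$ denote positive constants which may change from line to line.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

In this section and in Section \ref{sec:torus} we fix $z$ and set
\[
\ell=\log n,\qquad g=(\log\ell)^2,\qquad v_n^2=2\ell(2\ell-2\log\ell+z),\qquad\Psi(b)=1-\E\exp(-b\kappa e^{-z}Z).
\]
Let $X$ be the rate one simple random walk on $\Z_n^2$, started from a uniform point. Let $\zeta>0$ be an independent time with density proportional to $\exp(-|t/n^2-v_n^2/\pi|)$, and let $U$ be the set of points not visited by time $\zeta$. We return to the lazy walk in Section \ref{sec:end}.

Choose $k\in[g^{25},g^{25}+1)$ so that $ne^{-k}$ is a power of $2$. Fix a family of squares of side $ne^{-k}$ in $[0,n)^2$, called \emph{boxes}, which are at mutual torus distance at least $ne^{-k-g}$ and cover all but a fraction $O(e^{-g})$ of the torus. We take their corners at multiples of a power of $2$ exceeding $\sqrt n$.

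An \emph{$m$-square} is a dyadic square of side $2^m$. A point of a set $A$ is \emph{$m$-thin} if its $m$-square contains fewer than $\exp(m^{1/10})$ points of $A$. For a family $\Gamma$ of $r$-squares inside a dyadic square $T$, let $\|\Gamma\|_T$ be the number of dyadic subsquares of $T$ which contain a member of $\Gamma$. The $4$-ary tree has at most $16^j$ rooted subtrees with $j$ vertices, so
\begin{equation}\label{eq:kraft}
\sum_{\Gamma\ne\emptyset}2^{|\Gamma|}e^{-5\|\Gamma\|_T}\le1 .
\end{equation}
For $A\subset A'$, the \emph{$(A,A')$-blocks} of a path are its successive pieces running from an entrance into $A$ to the next exit from $A'$. Given the rest of a random walk path and the endpoints of the blocks, the blocks are independent walks conditioned on their exit points. For an $r$-square $B$, let $B^\circ$ be the set of points at distance at least $2^r/r$ from $B^c$. Call $B$ \emph{quiet} if there are at most $r^4$ $(B^\circ,B)$-blocks.

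Given $r$ and $\eta>0$, a square $Q$ with $N=|U\cap Q|$ is \emph{regular} if the following hold, where $C_1$ is a large absolute constant.
\begin{enumerate}[(R1)]
\item For each nonempty pattern $A$, the number of $r$-squares of $Q$ in which $U$ has pattern $A$ is within $\eta N$ of $4^{-r}\nu_r(A)N$.
\item At most $C_1r^{-1/5}N$ points of $U\cap Q$ lie in $r$-squares which are not quiet.
\item $U\cap Q$ lies in a dyadic square $T$ of side at most $\exp(N^{1/10})$, and all but $C_1r^{-1/5}N$ of its points lie in a family $\Gamma$ of $r$-squares with $\|\Gamma\|_T\le C_1r^{-1/5}N$.
\end{enumerate}
The next two statements are proved in Sections \ref{sec:torus} and \ref{sec:small}, respectively.

\begin{proposition}\label{prop:structure}
Fix $\lambda,\eta>0$ and a large $r$. The probability that some box contains at least $\lambda\ell$ points of $U$ tends to $\Psi(1/\lambda)$. With probability tending to $1$, all such boxes are regular, $U$ is contained in the union of the boxes, $|U|\le\ell^4$, and $X(\zeta)$ is at distance more than $\sqrt n$ from $U$.
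\end{proposition}

\begin{lemma}\label{lem:nu}
Sample $(x,A)$ with probability $4^{-r}\nu_r(A)\one_{\{x\in A\}}$. For $m\le r$, the point $x$ is $m$-thin with probability at most $Cm^{-1/5}$. Given $x$, increasing functions of $A$ are positively correlated.
\end{lemma}

Taking $m=r$ gives $1/\E|A_r|\le Cr^{-1/5}$. By the variational formula for relative entropy, every positive function $H$ with mean at most $2$ under fair bits therefore satisfies
\begin{equation}\label{eq:var}
\E\log H(f_r)\le(\h_r+Cr^{-1/5})\,\E|A_r| .
\end{equation}
Let $\chi_A(f)=2^{|A|}\one_{\{f=0\text{ on }A\}}$. This is the density of the marking which is $0$ on $A$ and fair elsewhere. Let $\Delta(U)$ be the total variation distance between fair bits and the marking with density $\E\chi_U$. Below, $C_2$ is a large absolute constant, $r$ is large and fixed, and $\eta$ is small in terms of $r$ and $\lambda$.

\subsection{Lower Bound}

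\begin{lemma}\label{lem:lower}
If $\lambda(\h_r-C_2r^{-1/5})>2$, then $\liminf\Delta(U)\ge\Psi(1/\lambda)$.
\end{lemma}

\begin{proof}
Let $\CL_r=\E\chi_{A_r}$ be the density of $f_r$. Consider the event that, for some dyadic $T$ and some nonempty family $\Gamma$ of $r$-squares in $T$,
\[
\sum_{B\in\Gamma}\log(1+\CL_r(f|_B))-5\|\Gamma\|_T\ge(2+\eta)\ell .
\]
There are at most $2n^2$ choices of $T$. By Markov's inequality and \eqref{eq:kraft}, the event has probability at most $2n^{-\eta}$ under fair bits.

Now let $f$ be $0$ on $U$, and suppose that some regular box has $N\ge\lambda\ell$ points. Let $F(A)$ be the mean of $\log(1+\CL_r)$ under the density $\chi_A$. Then $\E F(A_r)\ge\h_r\E|A_r|$, and Jensen's inequality gives $0\le F(A)\le\log(1+2^{|A|})\le2|A|$. Take $T,\Gamma$ from (R3). By (R1) and (R3), the conditional mean of the left side above is at least $(\h_r-Cr^{-1/5})N$. Given $U$ the summands are independent and bounded, so the event has conditional probability $1-o(1)$. Proposition \ref{prop:structure} completes the proof.
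\end{proof}

\subsection{Upper Bound}\label{sec:upper}

A quiet square communicates with the rest of the path only through the endpoints of its blocks. For $A\subset B^\circ$, let $q(A)$ be the sum, over all lists of at most $r^4$ pairs of endpoints, of the probability that independent $(B^\circ,B)$-blocks with these endpoints leave exactly $A$ unvisited in $B^\circ$. Counting the lists gives $\sum_Aq(A)\le e^{r^6}$.

\begin{lemma}\label{lem:dom}
There is an event $\CG_0$ of probability $1-o(1)$ with the following property. Let $J$ be a set of boxes, $\Gamma$ a family of $r$-squares in these boxes, and $A_B\subset B^\circ$ nonempty sets for $B\in\Gamma$. In each $Q\in J$ containing no member of $\Gamma$, fix a point $x_Q$. Then
\[
\p[\CG_0;\text{ all }x_Q\in U;\text{ each }B\in\Gamma\text{ is quiet and }U\cap B^\circ=A_B]\le n^{-(2-3\eta)|J|}\prod_{B\in\Gamma}q(A_B).
\]
\end{lemma}

\begin{proof}
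Run the walk forever. Around each point of a grid of spacing about $ne^{-2k-g}$, draw the discs of radii $ne^{-2k}$ and $ne^{-2k+g}$, rounded to unions of $r$-squares. Call their blocks \emph{long}. We use the following estimate \cite[Lemma 3.2]{DPRZ06}. For fixed small $\delta$ and concentric discs of radii $R_1<R_2<n/2$ with $R_1$ and $R_2/R_1$ large, the time needed to complete $M$ blocks lies in $(1\pm\delta)\frac2\pi n^2M\log(R_2/R_1)$, except with probability
\begin{equation}\label{eq:dprz}
2\exp\big(-c\delta^2M\log(R_2/R_1)/\log(n/R_1)\big).
\end{equation}
Let $\CG_0$ be the event that each of the $e^{O(k)}$ grid points has completed $M=\lfloor2(1-\eta)\ell^2/g\rfloor$ long blocks by time $\zeta$, and that $X(\zeta)$ is at distance more than $\sqrt n$ from $U$. Then $\p[\CG_0]\to1$.

In each $Q\in J$ choose a target, either $\{x_Q\}$ or one of the sets $B^\circ$ with $B\in\Gamma$, and take the nearest grid point. Let $\CE$ be the event that, for every $Q\in J$, at most $r^4$ of the first $M$ long blocks there meet the target. The discs belonging to different boxes are disjoint. Given the past, a long block meets its target with probability at least $(1-o(1))g/\ell$, by \eqref{eq:green} below. Comparison with independent binomial variables gives $\p[\CE]\le n^{-(2-3\eta)|J|}$.

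Delete the $(B^\circ,B)$-blocks for all $B\in\Gamma$, keep their endpoints, and condition on what remains. This determines $\CE$. The event in the lemma implies $\CE$. It also implies that for each $B\in\Gamma$ there is $j\le r^4$ such that the first $j$ deleted blocks of $B$ leave exactly $A_B$ unvisited in $B^\circ$. The latter has conditional probability at most $\prod q(A_B)$.
\end{proof}

\begin{lemma}\label{lem:upper}
If $\lambda(\h_r+C_2r^{-1/5})<2$, then $\limsup\Delta(U)\le\Psi(1/\lambda)$.
\end{lemma}

\begin{proof}
Call $B$ \emph{heavy} if $|U\cap B|\ge r^7$. Call a point of $U\cap B$ \emph{exceptional} if it lies outside $B^\circ$, or $B$ is not heavy, or $B$ is not quiet. Let $H=\sum_Aq(A)\chi_A$. Let $F(A)$ be the mean of $\log(1+H)$ under $\chi_A$ if $|A|\ge r^7$, and $0$ otherwise. Since $\log(1+H)\le r^6+\log(1+e^{-r^6}H)$, \eqref{eq:var} gives $\E F(A_r)\le(\h_r+Cr^{-1/5})\E|A_r|$.

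Let $\CG$ be the event that $\CG_0$ holds, that $U$ lies in the boxes and $|U|\le\ell^4$, and that every box $Q$ satisfies
\[
|U\cap Q|<\lambda\ell,\qquad\sum_{B\subset Q}F(U\cap B)\le(\h_r+Cr^{-1/5})\lambda\ell,
\]
and has at most $Cr^{-1/5}\lambda\ell$ exceptional points. For regular boxes the last two conditions follow from the first, by (R1), (R2) and Lemma \ref{lem:nu}. For boxes with fewer than $\eta\ell$ points they are automatic. Proposition \ref{prop:structure}, applied with $\lambda$ and with $\eta$, gives $\p[\CG]\to1-\Psi(1/\lambda)>0$. By convexity it suffices to show that $\Delta\to0$ for the walk conditioned on $\CG$.

Let $U,U'$ come from two independent conditioned walks. Let $f$ be $0$ on $U$ and fair elsewhere, and let $\E'$ average over the second walk. The density at $f$ is
\[
\CL=\E'\chi_{U'}(f)=\CL^0+\CL^1,
\]
where $\CL^0$ is the contribution of $\{U'\cap U=\emptyset\}$. Clearly $\E\CL^0\le1$. We claim that $\CL^1\to0$ in probability.

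Condition on the first walk and on $f$ in its heavy squares. By Hoeffding's inequality, with probability $1-o(1)$ every box $Q$ satisfies
\begin{equation}\label{eq:score}
\prod_{B\subset Q\text{ heavy}}(1+H(f|_B))\le n^{(\h_r+Cr^{-1/5})\lambda+\eta}.
\end{equation}
Let $\widehat U$ be the union of $U$ and its heavy squares. Let $J$ be the set of boxes in which $U'$ meets $\widehat U$, which is nonempty if $U'\cap U\ne\emptyset$. Let $\Gamma$ consist of those heavy squares of $U$ which are quiet for the second walk and have $A_B=U'\cap B^\circ\ne\emptyset$. Average $\chi_{U'}(f)$ over the remaining lamps. Points of $U'\setminus\widehat U$ contribute a factor $1$. A point of $U'\cap\widehat U$ outside the sets $A_B$ contributes at most $2$, and it is exceptional for one of the two walks. So the average is at most
\[
n^{Cr^{-1/5}\lambda|J|}\prod_{B\in\Gamma}\chi_{A_B}(f).
\]
Now sum over $J$, $\Gamma$, the sets $A_B$ and the points $x_Q\in\widehat U$, using Lemma \ref{lem:dom}. The conditional mean of $\CL^1$ is at most
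\[
\frac1{\p[\CG]}\sum_{J\ne\emptyset}\ \prod_{Q\in J}\Big(|\widehat U|\,n^{-2+3\eta+Cr^{-1/5}\lambda}\prod_{B\subset Q\text{ heavy}}(1+H(f|_B))\Big).
\]
By \eqref{eq:score} and the hypothesis on $\lambda$, each factor is at most $n^{-c}$. At most $\ell^4$ boxes meet $U$, so the sum tends to $0$. This proves the claim.

It follows that $\E[\CL\wedge3]\le1+o(1)$. Also $\E[1/\CL]\le1$, because $f$ has density $\CL$. The function $x\wedge3+1/x-2$ is nonnegative and is bounded away from $0$ outside any neighborhood of $1$. Hence $\CL\to1$ in probability, and $\Delta=\E(1-1/\CL)^+\to0$.
\end{proof}

\subsection{The Constant $\h$}\label{sec:end}

\begin{lemma}\label{lem:pos}
We have $\liminf_r\h_r>0$.
\end{lemma}

\begin{proof}
Fix a large integer $b$ and let $T=[0,2^r)^2$ with $r\ge b^{20}$. Summing over all families $\Gamma$ of $b$-squares, put $H=\sum_\Gamma e^{-5\|\Gamma\|_T}\chi_{\bigcup\Gamma}$. By \eqref{eq:kraft}, $H$ has mean at most $2$.

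Let $\Gamma$ consist of the $b$-squares contained in $A_r$ whose points are not $m$-thin for any $m=2^jb^{20}\le r$. In Lemma \ref{lem:nu}, given $x$, the $b$-square $B$ of $x$ lies in $A$ with probability $e^{-2\cp(B)}\ge c4^{-b}$. The two assertions of that lemma then give $\E[4^b|\Gamma|]\ge c4^{-b}\E|A_r|$. Moreover,
\[
\|\Gamma\|_T\le b^{20}|\Gamma|+|A_r|\sum_{m=2^jb^{20}}me^{-m^{1/10}}\le b^{20}|\Gamma|+e^{-b^2/2}|A_r| .
\]
Since $\log H(f_r)\ge4^b|\Gamma|\log2-5\|\Gamma\|_T$, \eqref{eq:var} yields $\liminf\h_r\ge c4^{-b}-5e^{-b^2/2}>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The function $\Psi$ is continuous and strictly increasing. By Lemmas \ref{lem:lower}, \ref{lem:upper} and \ref{lem:pos}, for all large $r$ and $r'$,
\[
\Psi\big(\tfrac12(\h_r-C_2r^{-1/5})\big)\le\liminf\Delta(U)\le\limsup\Delta(U)\le\Psi\big(\tfrac12(\h_{r'}+C_2r'^{-1/5})\big).
\]
So the limit \eqref{eq:h} exists and is positive, and $\Delta(U)\to\Psi(\h/2)$. Convexity of relative entropy gives $\h\le\log2$.

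The density $\E\chi_U(f)$ is increasing in the zero set of $f$, hence so is the event that it exceeds $1$. Therefore $\Delta(U_1)\le\Delta(U_2)+\p[U_1\not\subset U_2]$ under any coupling of two random sets. Let $U_t$ be the unvisited set of the lazy walk at time $t$, with uniform start. For fixed $\delta>0$, comparing numbers of jumps gives a coupling in which $U_{t_n(z+\delta)}\subset U\subset U_{t_n(z-\delta)}$ with probability $1-o(1)$. The limit is continuous in $z$, so $\Delta(U_t)\to\Psi(\h/2)$ whenever $t=t_n(z)+o(n^2\ell)$.

By convexity, $d_n(t)\ge\Delta(U_t)$. Conversely, let $t'=\lceil n^2\sqrt\ell\,\rceil$, which is much larger than the uniform mixing time of the torus. Given the positions at times $0$ and $t+2t'$, the path during $[t',t+t']$ is within $o(1)$ in total variation of a stationary path. The monotonicity of $\Delta$ now gives $d_n(t+2t')\le\Delta(U_t)+o(1)$.
\end{proof}

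\section{Coverage Estimates}\label{sec:disc}

In this section $s$ is a large parameter, and
\[
g=(\log s)^2,\qquad w=g^3 .
\]
A quantity is \emph{negligible} if it is $O(e^{-cg})$. When a result is applied with another value in place of $s$, the numbers $g$ and $w$ change accordingly. We write $p_t$ for the centered Gaussian density of variance $t$. We often use the fact that a Brownian bridge of length $t$ between $b,b'>0$ stays positive with probability
\begin{equation}\label{eq:ballot}
1-e^{-2bb'/t}.
\end{equation}

\subsection{Excursions in a Disc}

The disc of \emph{level} $\sigma$ is $D(o,\sigma)=\{x\in\Z^2:|x-o|<e^{\sigma-c_0}\}$. Let $G$ be $\pi/2$ times its Green's function. For $\sigma\ge g$ and $|x'-o|\le Ce^{\sigma-g}$, optional stopping gives
\begin{equation}\label{eq:green}
G(x,x')=\sigma-a(x-x')+O(e^{-g}).
\end{equation}
Let $v=2\sigma+y\ge0$. Under $\p_{\sigma,y}$ we take a Poisson process of nearest-neighbor paths with both endpoints outside $D(0,\sigma)$ and all other vertices inside. A path of $j\ge2$ steps has intensity $\pi^{-1}v^24^{-j}$, and each visit lasts an exponential time of mean one. Let $U$ be the unvisited part of the disc, and let $L(x)$ be $\pi/2$ times the time spent at $x$, so that $L(x)$ has mean $v^2/2$. The \emph{trace} in a square is the unordered collection of maximal subpaths inside it.

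For $x\in A$, let $e_A(x)$ be $2/\pi$ times the probability that a walk from $x$ leaves the disc before returning to $A$. Let $\cp_\sigma(A)$ be the mass of $e_A$. By reversibility, the paths meeting $A$ enter it according to a Poisson process of intensity $\frac12v^2e_A$, and then continue as independent walks. Thus
\begin{equation}\label{eq:cap}
\p_{\sigma,y}[A\subset U]=e^{-v^2\cp_\sigma(A)/2},\qquad\sum_{x'}G(x,x')e_A(x')=1\quad(x\in A).
\end{equation}
In particular, if $A$ consists of at most three points within $Ce^{\sigma-g}$ of the center, at mutual distances at least $e^{\sigma-d}$ with $1\le d=o(\sigma)$, then
\begin{equation}\label{eq:three}
\cp_\sigma(A)=(1+O(d/\sigma))\,|A|/\sigma .
\end{equation}
Conditioning on $x\in U$ simply deletes the paths through $x$.

\begin{lemma}\label{lem:decouple}
Let $g^2\le\sigma\le s$. Let $D^-\subset D\subset D^+$ be discs of levels $\sigma-g,\sigma,\sigma+g$ such that, for some point $x$, the disc of each level $\rho$ is centered within $e^{\rho-g}$ of $x$. Take $M\le s^5$ independent walks from the inner boundary of $D$, each stopped on leaving $D^+$ and conditioned on its exit point. Let $R^2/2g$ be a sum of $M$ independent standard exponentials. For every $[0,1]$-valued function $H$ of the unordered $(D^-,D)$-blocks,
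\[
\E H=(1+O(e^{-g/2}))\,\E\big[\E_{\sigma,R-2\sigma}H\big]+O(e^{-s^2}),
\]
where the Poisson process is translated to $D$.
\end{lemma}

\begin{proof}
We use two standard facts \cite[Section 6.3 and Proposition 6.6.1]{LL}. The exit distributions of $D^+$ from any two points in or next to $D$ agree up to factors $1+O(e^{-g})$. From a point at distance at least $ce^\sigma$, the entrance distribution of $D^-$ is $(1+O(ge^{-g}))\hm_{D^-}$.

From a point next to the circle bounding $D$, the walk enters $D^-$ before leaving $D^+$ with probability $\frac12+O(e^{-g})$, by optional stopping of $a(\cdot-x)$. Subtracting the paths which leave $D^+$ first, we see that it does so at $u$ with probability $(\frac12+O(ge^{-g}))\hm_{D^-}(u)$. In the same way, the probability of leaving $D^+$ at a given point without entering $D^-$ is $\frac12+O(e^{-g})$ times the probability of leaving at that point. The same subtraction, started at half the radius of $D$, shows that $e_{D^-}$ is proportional to $\hm_{D^-}$ up to factors $1+O(g^2e^{-g})$. By \eqref{eq:green} and \eqref{eq:cap}, its mass is $(1+O(e^{-g}))/g$.

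Consider the model in which the number of blocks is a sum of $M$ independent geometric variables of mean one, and the blocks are independent walks started from $\hm_{D^-}$. A Poisson variable with standard exponential mean is geometric of mean one. So both laws in the lemma agree with this model up to a factor $1+O(g^2e^{-g})$ per walk and per block. Under either law there are at most $s^6$ blocks, except with probability $O(e^{-s^2})$.
\end{proof}

\subsection{The View from an Unvisited Point}

Call a dyadic square $Q$ \emph{admissible} if it lies in the largest square $[0,2^m)^2$ with $2^m\le e^{s-2g}$, and its side is $e^{s-\gamma}$ with $\gamma\le s^{1/5}$. Let $N=|U\cap Q|$ and $|y|\le s^{2/3}$. The \emph{rooted law} is
\[
\Q_{s,y}[\text{root}=x,\ \cdot\ ]=\p_{s,y}[x\in U,\ \cdot\ ]\big/\E_{s,y}N,\qquad x\in Q .
\]
We also write $\Q$ for its expectation. Given the paths, the root is uniform in $U\cap Q$. By \eqref{eq:green} and \eqref{eq:cap}, its marginal is uniform in $Q$ up to factors $1+O(e^{-g})$, and
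\begin{equation}\label{eq:mean}
\E_{s,y}N=(1+O(e^{-g}))\,|Q|\,e^{-2s-2y-y^2/2s}.
\end{equation}
The \emph{grid levels} are $\rho_i=s-ig$ for $0\le i\le p$, where $\rho_p\in[g^2,g^2+g)$. For $i\le p+1$, take the largest dyadic square of side at most $e^{\rho_i-2g}$ containing the root. Let $o_i$ be its lower left corner, $Q_i$ its intersection with $Q$, and $D_i=D(o_i,\rho_i)$. Note that $Q_i\subset D_{i+1}$. Let $\CF_i$ be generated by the paths with their $(D_i,D_{i-1})$-blocks deleted and the endpoints kept, and let $\CF_0$ be trivial.

\begin{lemma}\label{lem:spine}
On an extension of $\Q_{s,y}$ there is a continuous process $\beta$ on $[0,s]$ with the following properties.
\begin{enumerate}[(i)]
\item Outside a set which is negligible for both laws, the law of $\beta$ has density $1+o(1)$ with respect to the Brownian bridge from $\beta(0)=0$ to $\beta(s)=y$.
\item For $i\le p$, given $Q_i$, $\CF_i$ and $\beta|_{[\rho_i,s]}$, the root and the trace in $Q_i$, translated by $-o_i$, have the law $\Q_{\rho_i,\beta(\rho_i)}$ for the square $Q_i-o_i$. This holds up to a negligible total variation error in the joint law.
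\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x\in Q$ and first work under $\p_{s,y}$. Let $M_i$ be the number of $(D_i,D_{i-1})$-blocks. Let $R$ be a Bessel process of dimension $0$, run downward from $R(s)=v$. Its transition from $\rho_{i-1}$ to $\rho_i$ has the following description: sample a Poisson variable $M'_i$ of mean $R(\rho_{i-1})^2/2g$, and let $R(\rho_i)^2/2g$ be a sum of $M'_i$ standard exponentials. Except with probability $O(e^{-s^2})$, we have $R\le s^2$ and all $M'_i\le s^5$.

By Lemma \ref{lem:decouple} and induction, probabilities for $(M_i)$ and $(M'_i)$ agree up to a factor $1+O(e^{-g/3})$ and an additive error $O(e^{-s^2/2})$. Sample $R$ from its conditional law given $(M'_i)=(M_i)$. Then $R|_{[\rho_i,s]}$ depends on the paths only through $M_1,\dots,M_{i+1}$. So Lemma \ref{lem:decouple} also shows, with the same errors, that given $\CF_i$ and $R|_{[\rho_i,s]}$ the trace in $Q_i$ has the law $\p_{\rho_i,R(\rho_i)-2\rho_i}$. Since $\p_{s,y}[x\in U]\ge e^{-3s}$, these errors remain negligible when we restrict to $x\in U$, sum over $x$ and normalize. Put $\beta(t)=R(t)-2t$, and extend $\beta$ to $[0,\rho_p]$ by a Brownian bridge. This gives (ii).

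Write $\rho=\rho_p$. Up to negligible errors, rooting weights the Bessel law by $\exp(v^2/2s-R(\rho)^2/2\rho)$. Let $\tau$ be the level at which $R$ is absorbed at $0$. Under the weighted law,
\[
\tau\ge\rho\quad\text{has probability}\quad\exp\big(v^2/2s-v^2/2(s-\rho)\big)\le e^{-\rho}.
\]
On positive paths, the Bessel law has density $(v/R(\rho))^{1/2}\exp(-\frac38\int_\rho^sR^{-2})$ with respect to Brownian motion, by Girsanov's theorem. Hence on positive paths the weighted law has density
\[
\Big(\frac{\rho v}{sR(\rho)}\Big)^{1/2}\exp\Big(-\frac38\int_\rho^sR(t)^{-2}dt\Big)
\]
with respect to the Brownian bridge from $v$ at $s$ to $0$ at $0$. This is $1+o(1)$ if $|\beta(t)|\le2t^{3/4}$ on $[\rho,s]$. The complementary event is negligible for the bridge. It is also negligible for the weighted law, because the density is bounded in $L^{3/2}$.
\end{proof}

\begin{lemma}\label{lem:size}
Let $0\le y\le s^{2/3}$. Outside a negligible event,
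\begin{gather}
|U\cap Q_i\setminus Q_{i+1}|\le e^{w/2-2\beta(\rho_i)}\quad(i<p),\label{eq:annulus}\\
-2\min_{[0,s-\gamma]}\beta-w\le\log N\le-2\min_{[0,s]}\beta+w.\label{eq:size}
\end{gather}
For $|y|\le s^{2/3}$ and $t\ge0$,
\begin{equation}\label{eq:few}
\Q_{s,y}[N\le e^t]\le C(t+w)(|y|+\gamma+t+w)/s .
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $-\sqrt{g\rho_i}\le\beta(\rho_i)\le2\rho_i^{3/4}$ for all $i$, and that the root is at distance at least $e^{\rho_i-5g}$ from $Q_i\setminus Q_{i+1}$. Apply Lemma \ref{lem:spine}(ii) at $\rho=\rho_i$, and let $u=2\rho+\beta(\rho)$. By \eqref{eq:three}, the conditional mean of the left side of \eqref{eq:annulus} is at most
\[
\exp(2\rho-u^2/2\rho+Cg)\le e^{Cg-2\beta(\rho)}.
\]
Markov's inequality gives \eqref{eq:annulus}. Since $|Q_p|\le e^{w/2}$, the upper bound in \eqref{eq:size} follows.

Any rooted law satisfies $\Q[N\le b]\le b/\E N$. For $\rho_i\le s-\gamma$, the unrooted mean for $Q_i$ at $(\rho_i,\beta(\rho_i))$ is at least $e^{-2\beta(\rho_i)-Cg}$ when $\beta(\rho_i)\le0$. So $N\ge e^{-2\beta(\rho_i)-w/2}$ outside a negligible event; for $\beta(\rho_i)>0$ this is trivial. Outside a negligible event, $\beta$ oscillates by at most $g^2$ between grid levels and on $[0,\rho_p]$. This gives the lower bound.

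For $y\ge0$, \eqref{eq:few} follows from \eqref{eq:size} and \eqref{eq:ballot} by conditioning on $\beta(s-\gamma)$. Given the root, $U$ is stochastically decreasing in $y$, which handles $y<0$.
\end{proof}

\subsection{Small Scales}\label{sec:small}

\begin{lemma}\label{lem:thin}
For $|y|\le s^{2/3}$ and $1\le m\le s/2$, the root is $m$-thin with probability at most $Cm^{-1/5}$.
\end{lemma}

\begin{proof}
We may assume that $m$ is large. For $s^{1/4}\le\sigma\le s/2$, the event $|\beta(\sigma)|>\sigma^{2/3}$ is negligible. If $s\le m^3$, apply Lemma \ref{lem:spine}(ii) at the grid level $\sigma$ with $\sigma-m\log2\in[2g,3g)$. The $m$-square of the root is admissible at level $\sigma$, and \eqref{eq:few} bounds the probability by $Cm^{1/10+2/3-1}$. If $s>m^3$, apply Lemma \ref{lem:spine}(ii) at the grid level nearest to $\sqrt s$, and repeat until the first case applies. The errors sum to at most $C/m$.
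\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nu}]
Averaging the second identity of \eqref{eq:cap} against $\hm_A$ gives $1/\cp_s(A)=s-\cp(A)+O(e^{-g})$. Hence
\[
e^{v^2/2s}\,\p_{s,y}[A\subset U]\to e^{-2\cp(A)},
\]
uniformly in $|y|\le s^{2/3}$ and over translates of $A$ in admissible squares. By inclusion--exclusion, $e^{v^2/2s}$ times the law of the pattern in an $r$-square converges, on nonempty patterns, to a measure satisfying \eqref{eq:nu}. So the law in the lemma is the limit of the law of the root and the pattern in its $r$-square. The assertions follow from Lemma \ref{lem:thin} and from Harris' inequality for the Poisson process of paths avoiding $x$.
\end{proof}

\begin{lemma}\label{lem:regular}
Fix $r$ and $\eta$. For $|y|\le s^{2/3}$, the probability $\Q_{s,y}[N\ge\exp(s^{1/30}),\ Q\text{ is not regular}]$ is negligible.
\end{lemma}

\begin{proof}
Let $\sigma=\rho_i$ be the grid level nearest to $g^7$. Let $\phi(x)$ be a bounded function of $x$ and the trace in its $m$-square, where $m\le2g^6$. Suppose that $\Q_{\sigma,y'}[\phi(\text{root})]\le b$ for all $|y'|\le\sigma^{2/3}$. Let $\bar\phi$ be the average of $\phi$ over $U\cap Q$. We claim that for fixed $\delta>0$,
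\begin{equation}\label{eq:lln}
\Q_{s,y}[N\ge\exp(s^{1/30}),\ \bar\phi\ge b+2\delta]\quad\text{is negligible}.
\end{equation}
Let $\psi(t)=(t-1)^+\wedge1$ and $H=\psi(2N\exp(-s^{1/30}))\,\psi((\bar\phi-b)/\delta)$. Let $H'$ be the same quantity computed from the $m$-squares which avoid $D_{i-1}$. It is $\CF_i$-measurable. At most $e^{3\sigma}$ points have been discarded, so $|H-H'|$ is negligible. Also $|\beta(\sigma)|\le\sigma^{2/3}$ outside a negligible event. Up to negligible terms, the uniformity of the root and Lemma \ref{lem:spine}(ii) give
\[
\delta\,\Q[H]\le\Q[(\bar\phi-b)H]=\Q[(\phi(\text{root})-b)H]=\Q[(\phi(\text{root})-b)H']\le0 .
\]
This proves \eqref{eq:lln}.

For (R1), take $\phi$ to be $\pm1/|A|$ times the indicator of the pattern $A$, and use the convergence in the preceding proof.

For (R2), consider $\p_{\sigma,y'}$ conditioned on $x\in U$, with $x\in B$. Each $(B^\circ,B)$-block ends with a path from $B^\circ$ to $B^c$ which does not return to $B^\circ$. By the Dirichlet principle, the weights $4^{-j}$ of such paths sum to at most $Cr$. From either endpoint, the probability of leaving the disc before hitting $x$ is at most $Cr/\sigma$, by \eqref{eq:green}. So the mean number of blocks is at most $C\sigma^2\cdot r\cdot(r/\sigma)^2$, and $B$ fails to be quiet with probability at most $C/r$. Apply \eqref{eq:lln} to the indicator of this event.

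For (R3), let $\phi$ indicate that $x$ is $m$-thin for some $m=2^jr\le2g^6$. By Lemma \ref{lem:thin} we may take $b=Cr^{-1/5}$. Let $\Gamma$ consist of the $r$-squares of the points with $\phi=0$, and let $T=Q$. For each such $m$ and each $m'\ge m$, at most $N\exp(-m^{1/10})$ of the $m'$-squares meet $\Gamma$. Therefore
\[
\|\Gamma\|_T\le N\sum_{m=2^jr}me^{-m^{1/10}}+2sN\exp(-g^{3/5})\le Cr^{-1/5}N .
\]
Finally, the side of $T$ is at most $e^s\le\exp(N^{1/10})$.
\end{proof}

\subsection{Large Clusters}

\begin{proposition}\label{prop:llt}
Uniformly over admissible $Q$, over $s^{1/4}\le y\le s^{2/3}$, and over intervals $I\subset[s^{1/30},s^{1/10}]$ of length at most $1$,
\[
\Q_{s,y}[\log N\in I]=(|I|+o(1))\,y/s .
\]
\end{proposition}

\begin{proof}
Outside a negligible event, $\beta>0$ on $[s-\gamma,s]$, and so $|\log N+2\min\beta|\le w$. For the bridge, \eqref{eq:ballot} shows that $-2\min\beta$ has density $(1+o(1))y/s$ on $[0,3s^{1/10}]$. Hence $\log N$ falls in an interval of length $(1+o(1))w^2$ near $I$ with probability $(1+o(1))w^2y/s$.

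Let $I^\eps$ be the $\eps$-neighborhood of $I$. We will show that for fixed $\eps>0$, uniformly in $0\le\delta\le w^2$ and in $I\subset[s^{1/30},2s^{1/10}]$ with $|I|\le1$,
\begin{equation}\label{eq:shift}
\Q[\log N\in I]\le(1+o(1))\,\Q[\log N\in I^\eps-\delta]+o(y/s).
\end{equation}
Averaging over $\delta$ gives the upper bound in the proposition. For the lower bound, shrink $I$ by $\eps$ at both ends, translate it by $\delta$, apply \eqref{eq:shift} and average again.

Put $t=\inf I$ and $b=w^3$. The event $\log N\in I$ forces $|\min\beta+t/2|<b$, which has probability at most $Cby/s$.

\smallskip\noindent\emph{Step 1: the bridge is low in only one window.}
Let $\tau$ and $\tau'$ be the first and last points of $[0,s]$ at which $\beta=-t/2+b$. We claim that on $\{|\min\beta+t/2|<b\}$, except with probability $s^{-c}y/s$,
\begin{equation}\label{eq:tau}
2t^{3/2}\le\tau\le s/4,\qquad\tau'-\tau\le\sqrt t .
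\end{equation}
We may compute with the bridge. The event $\tau<2t^{3/2}$ is negligible. Let $y_1=y+t/2-b$. By the first passage density and \eqref{eq:ballot}, the contribution of $\tau>s/4$ is at most
\[
\frac{Cbt}{s^{3/2}p_s(y)}\int_0^s\frac{y_1}up_u(y_1)\,du\le\frac{Cbt}s ,
\]
since the integral is the probability that Brownian motion reaches $y_1$ by time $s$.

Now condition on $\tau\le s/4$ and on the path staying above $-t/2-b$. Let $\xi$ be its height above this barrier at $\tau+\sqrt t$. The law of $\xi$ is a Gaussian of positive mean and variance at least $\sqrt t/2$, restricted to $(0,\infty)$ and reweighted by an increasing function. So $\xi\ge t^{1/8}$ except with probability $Ct^{-1/8}$. Given such $\xi$, \eqref{eq:ballot} and concavity show that the path stays above $-t/2+b$ afterwards with probability at least $(1-2b/\xi)(1-2b/y)$. This proves \eqref{eq:tau}.

Let $d$ be the multiple of $g$ nearest to $t$, and let $\Sigma$ be a progression of grid levels with step $d$ spanning $[t^{3/2},s/2]$. By averaging over its offset, we can choose $\Sigma$ so that $[\tau,\tau']\subset(\sigma-d,\sigma)$ for some $\sigma\in\Sigma$, again except with probability $s^{-c}y/s$.

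\smallskip\noindent\emph{Step 2: the cluster is spread out in that window.}
Write $Q^\sigma$ for the square $Q_i$ with $\rho_i=\sigma$, and put $N_0=e^{t-b}$. Call a point of $U\cap Q$ \emph{$\sigma$-light} if its square $Q^{\sigma-d}$ has at most $N_0$ points of $U$. Call it \emph{$\sigma$-good} if, in addition, its square $Q^\sigma$ contains all but at most $N_0$ points of $U\cap Q$. Let
\[
\CA_\sigma=\{\beta\ge-t/2+b\text{ on }[\sigma,s]\}.
\]
By Step 1 and \eqref{eq:annulus}, on $\{\log N\in I\}$ and except with probability $s^{-c}y/s$, there is $\sigma\in\Sigma$ such that $\CA_\sigma$ holds and the root is $\sigma$-good.

The root is uniform in $U\cap Q$. By Markov's inequality we may therefore assume, at a cost of $o(y/s)$, that all but $N/g$ points are good for some element of $\Sigma$. If some point is $\sigma'$-good with $\sigma'<\sigma$, then at most $N_0$ points are $\sigma$-light, and the probability that the root is one of them is negligible. Otherwise every good point is $\sigma$-light. Let $\CS_\sigma$ be the event that the root is $\sigma$-light, that $\log|U\cap Q^\sigma|\in I^{1/g}$, and that all but $3e^t/g$ points of $U\cap Q^\sigma$ are $\sigma$-light. We have shown that
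\begin{equation}\label{eq:windows}
\Q[\log N\in I]\le\sum_{\sigma\in\Sigma}\Q[\CA_\sigma\cap\CS_\sigma]+o(y/s).
\end{equation}

\smallskip\noindent\emph{Step 3: thinning.}
Let $\CS'_\sigma$ be the event that the root is $\sigma$-light and $\log|U\cap Q^\sigma|\in I^{\eps/2}-\delta$. Let $|y'-y\sigma/s|\le\sqrt{g\sigma}$. Fix a root $x$ at distance at least $e^{\sigma-d-4g}$ from the complement of its square $Q^{\sigma-d}$; the other roots are negligible. Given $x$, we pass from $\Q_{\sigma,y'}$ to $\Q_{\sigma,y'+\delta/2}$ by adding an independent Poisson process of paths avoiding $x$. The parameter $v^2/2$ increases by $\delta\sigma+o(\sigma)$, and $\delta d/\sigma\to0$. So by \eqref{eq:three}, a point outside the square $Q^{\sigma-d}$ of $x$ stays unvisited with probability $(1+o(1))e^{-\delta}$. Two such points whose squares are neither equal nor adjacent both stay unvisited with probability $(1+o(1))e^{-2\delta}$.

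On $\CS_\sigma$, each light point has at most $9N_0=o(e^{t-\delta})$ light points in its own and the adjacent squares. Apply Chebyshev's inequality to the light points and Markov's inequality to the others. With probability $1-o(1)$, the number of unvisited points of $Q^\sigma$ is multiplied by $(1+o(1))e^{-\delta}$. Up to a negligible term, then,
\[
\Q_{\sigma,y'}[\CS_\sigma]\le(1+o(1))\,\Q_{\sigma,y'+\delta/2}[\CS'_\sigma].
\]
For the bridge, the density of $\beta(\sigma)$ on $\CA_\sigma$ is an increasing function times a Gaussian density of mean $y\sigma/s$ and variance at least $\sigma/2$. Its value at $y'+\delta/2$ is thus at least $1-o(1)$ times its value at $y'$. Lemma \ref{lem:spine} gives, up to a negligible term,
\[
\Q[\CA_\sigma\cap\CS_\sigma]\le(1+o(1))\,\Q[\CA_\sigma\cap\CS'_\sigma].
\]
On $\CA_\sigma\cap\CS'_\sigma$, \eqref{eq:annulus} shows that the root is $\sigma$-good and that $\log N\in I^\eps-\delta$. As $N>2N_0$, the root is good for at most one $\sigma$. Summing over $\sigma$ in \eqref{eq:windows} proves \eqref{eq:shift}.
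\end{proof}

We need clusters whose size is of order $s$, which is below the resolution $e^w$ of Lemma \ref{lem:size}. We reach them by applying Proposition \ref{prop:llt} at a much lower level.

\begin{proposition}\label{prop:tail}
Fix $r$ and $\eta$. Uniformly over admissible $Q$ with $\gamma\le10g$, over $g^4\le y\le s^{1/4}$, and over $\lambda$ in a compact subset of $(0,\infty)$,
\[
\p_{s,y}[N\ge\lambda s]=(1+o(1))\frac{y\,\E_{s,y}N}{\lambda s^2},\qquad
\p_{s,y}[N\ge\lambda s,\ Q\text{ is not regular}]=o\Big(\frac{y\,\E_{s,y}N}{s^2}\Big).
\]
\end{proposition}

\begin{proof}
Let $S$ be the grid level nearest to $g^{10}$. Its square $Q'$ is admissible at level $S$, and $\log s\sim S^{1/20}$. Let $\CA^\pm=\{\beta>\pm w\text{ on }[S,s]\}$. By Lemma \ref{lem:size}, outside a negligible event, $\CA^+$ implies $U\cap Q=U\cap Q'$, and $N\le s^4$ implies $\CA^-$.

Given $\beta(S)=y'$, the bridge gives $\CA^-\setminus\CA^+$ probability at most $Cw(y+|y'|)/s$. For $|y'|\le S^{2/3}$, \eqref{eq:few} gives $\Q_{S,y'}[|U\cap Q'|\le s^4]\le C(|y'|+S^{1/5})\log s/S$. Integrating over $y'$ yields
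\[
\Q[\{N\le s^4\}\setminus\CA^+]\le\frac{Cw\log s}s\Big(\frac y{\sqrt S}+1\Big)=o(y/s).
\]
For an event $\CE$ determined by the root and the trace in $Q'$, Lemma \ref{lem:spine} and \eqref{eq:ballot} give
\[
\Q[\CA^+\cap\CE]=\frac ys\Big((1+o(1))\int_w^{S^{2/3}}2(y'-w)\,p_S(y')\,\Q_{S,y'}[\CE]\,dy'+o(1)\Big).
\]
Apply Proposition \ref{prop:llt} and Lemma \ref{lem:regular} at level $S$, and note that $\int_0^\infty2y'^2p_S(y')\,dy'=S$. For intervals $I\subset[\frac12\log s,4\log s]$ of length at most $1$, we get
\[
\Q[\log N\in I]=(|I|+o(1))y/s,\qquad\Q[\log N\in I,\ Q\text{ is not regular}]=o(y/s).
\]
Finally, $\p_{s,y}[N\ge\lambda s,\ \cdot\ ]=\E_{s,y}N\cdot\Q[N^{-1};N\ge\lambda s,\ \cdot\ ]$. Sum over short intervals $I$. The range $N>s^4$ contributes at most $s^{-4}\E_{s,y}N$.
\end{proof}

\section{Proof of Theorem \ref{thm:cluster}}\label{sec:torus}

We return to the notation of Section \ref{sec:main}, and put $\eps=e^{-k}$ and $W=g^4$. Let $L(x)$ be $\pi/2$ times the time which $X$ spends at $x$ before $\zeta$. Let $P$ be the transition matrix of simple random walk, and let $K$ be the zero-average solution of $(I-P)K=\frac\pi2(\one_{\{0\}}-n^{-2})$. We use the standard estimate $K(x)=\log(n/(1+|x|))+O(1)$.

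\begin{lemma}\label{lem:first}
For all $x$ and $x'$, we have $\p[x\in U\mid X(0)=x']\le C\ell^3n^{-2}$.
\end{lemma}

\begin{proof}
The mean hitting time of $x$ is $u=\frac2\pi n^2(K(0)-K(\cdot-x))$, so its maximum is $u^*=\frac2\pi n^2(\ell+O(1))$. Off $x$ we have $(P-I)u=-1\le-u/u^*$, and $u\ge n^2-1$ by the formula for the mean return time. So $x$ is unvisited at time $t$ with probability at most $C\ell e^{-t/u^*}$. Integrate over $\zeta$.
\end{proof}

Let $\mu$ be the probability measure on $\Z_n^2$ proportional to $\vartheta(\cdot/\eps n)$, and define
\[
Y_x=2k+\frac{\mu*L(x)-v_n^2/2}{v_n}.
\]

\begin{lemma}\label{lem:gauss}
The walk can be coupled with $\Phi$ so that, except with probability $e^{-k^2}$,
\[
\sup_u|Y_{\lfloor nu\rfloor}-2k-\Phi_\eps(u)|\le\ell^{-1/10}.
\]
\end{lemma}

\begin{proof}
Except with probability $O(e^{-k^3})$, both fields vary by at most $C\eps\ell$ over distances $\eps^4$ in $u$. So it suffices to work on a net of $O(\eps^{-8})$ points $x$. Let $\phi=\frac\pi2(\mu(\cdot-x)-n^{-2})$ and $A(t)=\int_0^t\phi(X(t'))\,dt'$. Then $\mu*L(x)=A(\zeta)+\pi\zeta/2n^2$, and the last term is within $k^3$ of $v_n^2/2$ except with probability $O(e^{-ck^3})$.

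Let $o=X(0)$, and let $\tau$ be the moment at which the time spent at $o$ reaches $v_n^2/\pi$. We use the generalized second Ray--Knight theorem \cite{EKMRS}. It provides centered Gaussian fields $\psi,\psi'$ of covariance $K$, with $\psi$ independent of the walk, such that the local time at $\tau$ satisfies
\[
L_\tau+\tfrac12(\psi-\psi_o)^2=\tfrac12(\psi'-\psi'_o+v_n)^2 .
\]
Denote spatial averages by a bar. Averaging this identity, and then subtracting the average, gives
\begin{align*}
\pi\tau/n^2&=(v_n-\psi'_o)^2-\psi_o^2+\overline{\psi'^2}-\overline{\psi^2},\\
A(\tau)&=(v_n-\psi'_o)\,\mu*\psi'(x)+\psi_o\,\mu*\psi(x)+\frac1\pi\sum_{x'}\phi(x')(\psi'^2_{x'}-\psi^2_{x'}).
\end{align*}
The variables $\psi_o,\psi'_o$ have variance $O(\ell)$, and the convolutions have variance $O(k)$. The quadratic averages and sums have variance $O(k^2)$, and their means cancel. By the tail bounds for linear and quadratic Gaussian forms, except with probability $O(e^{-ck^3})$,
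\[
|\tau/n^2-v_n^2/\pi|\le\ell^{8/5},\qquad|A(\tau)-v_n\,\mu*\psi'(x)|\le\ell^{3/5}.
\]

To replace $\tau$ by $\zeta$, let $u=K*\mu(\cdot-x)$, so that $|u|\le Ck$ and $(I-P)u=\phi$. For $|\theta|\le c/k$, the process
\[
(1+\theta u(X(t)))\exp\int_0^t\frac{\theta\phi}{1+\theta u}(X(t'))\,dt'
\]
is a positive martingale. Its integrand is at least $\theta\phi-Ck\theta^2(\phi+\pi n^{-2})$. Take $\theta=\pm\ell^{-4/5}$ in the maximal inequality. On a given time interval of length $2n^2\ell^{8/5}$, the oscillation of $A$ is then at most $\ell^{5/6}$, except with probability $\exp(-c\ell^{1/30})$. Thus $Y_x-2k=\mu*\psi'(x)+O(\ell^{-1/6})$ on the net.

The Fourier coefficients of $K$ are $(2\pi|q|^2)^{-1}(1+O(|q|^2/n^2))$. Cut the series at $|q|=n^{1/4}$ and bound the remainder by Parseval's identity. This shows that the covariances of $\mu*\psi'$ and $\Phi_\eps(\cdot/n)$ differ by $O(n^{-c})$. The net has $n^{o(1)}$ points, so the square roots of the two covariance matrices also differ by $O(n^{-c})$, which gives the coupling.
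\end{proof}

Let $Q$ be a box with lower left corner $o$. Let $s=\ell-k+\gamma$ with $\gamma\in\{2g,6g\}$, so that $Q-o$ is admissible at level $s$. Let $D^-,D,D^+$ be the discs around $o$ of levels $s-g,s,s+g$. Let $\CF_Q$ be generated by the path up to time $\zeta$ with its $(D,D^+)$-blocks deleted and their endpoints kept. The durations of the blocks are not recorded. Let $\CE_Q\in\CF_Q$ be the event that $X(0),X(\zeta)\notin D^+$ and that the number $M$ of blocks is at most $\ell^5$. Define $R$ from $M$ as in Lemma \ref{lem:decouple}, and put $\y=R-2s$.

\begin{lemma}\label{lem:outside}
On $\CE_Q$, every $[0,1]$-valued function $H$ of the unordered $(D^-,D)$-blocks satisfies
\[
\E[H\mid\CF_Q]=(1+o(1))\,\E[\E_{s,\y}H\mid M]+O(e^{-\ell^2}).
\]
\end{lemma}

\begin{proof}
Let $T$ be the total duration of the deleted blocks. Their conditional law is that of independent walks with given exit points, reweighted by the density of $\zeta$ at the total duration of the path. Up to a constant, this weight lies between $e^{-T/n^2}$ and $e^{T/n^2}$. Each exit point has probability at least $c/n$ \cite[Lemma 6.3.7]{LL}. So a conditioned walk lasts longer than $be^{2(s+g)}$ with probability at most $Cne^{-cb}$. Taking $b\ge\ell^3$ shows that the weight is $1+o(1)$, outside an event whose weighted and unweighted probabilities are $O(e^{-\ell^2})$. Now apply Lemma \ref{lem:decouple} with parameter $\ell$.
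\end{proof}

We next compare $\y$ with $Y_x$ for $x\in Q$. Let $c_\vartheta=-\iint\vartheta(u)\vartheta(u')\log|u-u'|\,du\,du'$, so that $\sigma_\eps^2=k+c_\vartheta+\omega+o(1)$. Let $\mu_x=\mu(\cdot-x)$. Kac's moment formula gives, for $|b|\le c/g$,
\[
\log\E_{s,y}e^{b\,\mu*L(x)}=\frac{v^2}2\sum_{j\ge1}b^j\sum_{x_1,\dots,x_j}\mu_x(x_1)G(x_1,x_2)\mu_x(x_2)\cdots G(x_{j-1},x_j)\mu_x(x_j).
\]
By \eqref{eq:green}, the inner sum is at most $(Cg)^{j-1}$, and for $j=2$ it equals $\gamma-c_0+c_\vartheta+o(1)$. Also $v_n=2\ell-\log\ell+z/2+o(1)$. For $|y|\le5k$ and $|\theta|\le3$ we obtain
\begin{equation}\label{eq:laplace}
\log\E_{s,y}e^{-\theta Y_x}=-\theta\big(y+2\gamma+\log\ell-\tfrac z2\big)+\tfrac12\theta^2(\gamma-c_0+c_\vartheta)+o(1).
\end{equation}
Put $m(y)=\ell^{-2}e^{-2y-2\gamma}$. By \eqref{eq:mean} and \eqref{eq:laplace}, in the same range,
\begin{equation}\label{eq:match}
\E_{s,y}N=(1+o(1))\ell^2m(y),\qquad\E_{s,y}e^{-2Y_x}=(1+o(1))e^{z+2c_\vartheta-2c_0}m(y).
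\end{equation}
Under the law tilted by $e^{-2Y_x}$, the variable $e^{|Y_x-y|}$ has mean at most $e^{Cg}$.

\begin{lemma}\label{lem:y}
For $W\le b\le5k$,
\[
e^{2k}\,\E[m(\y);|\y|\le b,\ \CE_Q]\le Cb/\sqrt k,\qquad e^{2k}\,\p[\y<-W,\ \CE_Q]\le Ce^{-W}.
\]
\end{lemma}

\begin{proof}
For $H=e^{-2Y_x}\one_{\{|Y_x|\le2b\}}$ and $|y|\le b$, the preceding remarks give $\E_{s,y}H\ge c\,m(y)$. On the torus, Lemma \ref{lem:gauss} and a Gaussian change of measure give $\E H\le Ce^{-2k}b/\sqrt k$. Compare these using Lemma \ref{lem:outside}. For the second bound take $H=\one_{\{Y_x\le-W/2\}}$. By \eqref{eq:laplace} and monotonicity, $\E_{s,y}H\ge1/2$ for $y\le-W$. On the torus, $\E H\le Ce^{-2k-W}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:structure}]
The three assertions about the size and location of $U$ follow from Lemma \ref{lem:first}, Markov's inequality and time reversal. For each box define
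\[
I_Q=\one_{\{|U\cap Q|\ge\lambda\ell\}},\qquad
\xi_Q=\frac{e^{2c_0-2c_\vartheta-z}}{\lambda|Q|}\sum_{x\in Q}Y_xe^{-2Y_x}\one_{\{Y_x\ge g^2\}},
\]
and let $\Xi=\sum I_Q$ and $\Lambda=\sum\xi_Q$. There are at most $e^{2k}$ boxes, and $\xi_Q\le e^{-g^2}$. Lemmas \ref{lem:first} and \ref{lem:gauss} give $\E[\Xi+\Lambda]\le C\ell^3$. We show that $\p[\Xi=0]$ is close to $\E e^{-\Lambda}$ by a version of the Chen--Stein method \cite{AGG}.

\smallskip\noindent\emph{Step 1: the limit of $\Lambda$.}
Let $\bar Y=2k+\Phi_\eps$. The supremum of $-\Phi_\eps$ over a square of side $\eps$ has bounded mean, so Gaussian concentration and a union bound give $\p[\min\bar Y<-W]\le Ce^{-2W}$. The integral of $(1+|\bar Y|)e^{2k-2\bar Y}$ has mean $O(W^2/\sqrt k)$ over $\{|\bar Y|\le W\}$, and mean $O(\sqrt ke^{-g})$ over the complement of the rescaled boxes. Both tend to $0$. On the remaining set, Lemma \ref{lem:gauss} gives
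\[
Ye^{2k-2Y}=(1+o(1))\,e^{2c_\vartheta+2\omega}(2\sigma_\eps^2+\Phi_\eps)e^{-2\Phi_\eps-2\sigma_\eps^2}.
\]
By \eqref{eq:Z}, $\Lambda$ converges in law to $\kappa e^{-z}Z/\lambda$.

\smallskip\noindent\emph{Step 2: conditional means.}
By \eqref{eq:dprz}, $\p[M>\ell^5]\le e^{-\ell}$. Only $e^{O(g)}$ boxes have $X(0)$ or $X(\zeta)$ in $D^+$. Together with Lemma \ref{lem:first} and time reversal, this gives $\sum_Q\E[I_Q+\xi_Q;\CE_Q^c]\to0$.

Values of $\y$ outside $[W,5k]$ also contribute $o(1)$ to $\sum_Q\E[I_Q+\xi_Q]$. For $\y<-W$ this follows from Lemma \ref{lem:y}. For $y>5k$, monotonicity and \eqref{eq:laplace} give $\E_{s,y}[I_Q+\xi_Q]\le e^{-4k}$. For $|y|\le W$, \eqref{eq:few} gives
\[
\E_{s,y}I_Q\le\E_{s,y}N\,\big((\lambda\ell)^{-1}\Q_{s,y}[N\le\ell^4]+\ell^{-4}\big)\le Cg^3W\,m(y),
\]
and $\E_{s,y}\xi_Q\le CWm(y)$. By Lemma \ref{lem:y}, this range contributes $O(g^3W^2/\sqrt k)=o(1)$. All of this holds for both values of $\gamma$.

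For $W\le y\le5k$, Proposition \ref{prop:tail} and \eqref{eq:match} show that $\E_{s,y}I_Q$ and $\E_{s,y}\xi_Q$ both equal $(1+o(1))\,y\,m(y)/\lambda$.

Take $\gamma=2g$. Call two boxes \emph{neighbors} if their corners are within $ne^{-k+4g}$. Let $\Xi_Q$ and $\Lambda_Q$ be the sums over the boxes which are not neighbors of $Q$. They are $\CF_Q$-measurable, and $\Lambda-\Lambda_Q\le e^{Cg-g^2}$. If $G_Q$ is $\CF_Q$-measurable and $0\le G_Q\le2/(1+\Lambda_Q)$, then $\sum\xi_QG_Q\le2$, and Lemma \ref{lem:outside} gives
\begin{equation}\label{eq:comp}
\sum_Q\E[(I_Q-\xi_Q)G_Q]\to0,\qquad\sum_Q\E[I_QG_Q;\ Q\text{ is not regular}]\to0 .
\end{equation}
Since $\Lambda$ is tight, the choice $G_Q=1/(1+\Lambda_Q)$ proves the assertion about regularity.

\smallskip\noindent\emph{Step 3: neighbors.}
Let $J_Q$ be the event that $I_Q=I_{Q'}=1$ for some neighbor $Q'\ne Q$. Take $\gamma=6g$, so that all neighbors lie in $D^-$. On $J_Q$, the disc $D^-$ has two unvisited points at distance at least $e^{s-7g}$. By \eqref{eq:three}, for $y\ge W$,
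\[
\p_{s,y}[J_Q]\le e^{4s}\exp\big(-(2s+y)^2(1-Cg/s)/s\big)\le e^{Cg-3y}.
\]
By Lemma \ref{lem:y} with $b=5k$, the range $W\le\y\le5k$ contributes at most $e^{Cg-W}$ to $\sum_Q\p[J_Q]$. Step 2 handles the rest, so this sum tends to $0$.

\smallskip\noindent\emph{Step 4: Poisson approximation.}
Let $\varphi(j,b)=\int_0^1u^je^{-bu}\,du$. This function is $1$-Lipschitz in each variable and is at most $\min(1,1/b)$. Integration by parts gives
\[
b\,\varphi(j,b)-j\,\varphi(j-1,b)=\one_{\{j=0\}}-e^{-b},
\]
where the second term is absent if $j=0$. Therefore
\[
\p[\Xi=0]-\E e^{-\Lambda}=\sum_Q\E\big[\xi_Q\,\varphi(\Xi,\Lambda)-I_Q\,\varphi(\Xi-1,\Lambda)\big].
\]
Replacing both values of $\varphi$ by $G_Q=\varphi(\Xi_Q,\Lambda_Q)$ changes the sum by at most
\[
e^{Cg-g^2}\,\E[\Xi+\Lambda]+\sum_Q\p[J_Q]=o(1).
\]
By \eqref{eq:comp} and Step 1, $\p[\Xi=0]\to1-\Psi(1/\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cluster}]
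A disc of radius $\sqrt n$ meets at most one box. By (R3), if $|U|\le\ell^4$ then the unvisited points of a regular box lie in one such disc. So Proposition \ref{prop:structure} gives the theorem for $U$. The coupling $U_{t_n(z+\delta)}\subset U\subset U_{t_n(z-\delta)}$ and the continuity of the limit in $z$ give it for the lazy walk.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Abe} Y. Abe. Second order term of cover time for planar simple random walk. arXiv:1709.08151.
\bibitem{AGG} R. Arratia, L. Goldstein and L. Gordon. Two moments suffice for Poisson approximations: the Chen--Stein method. \emph{Ann. Probab.} 17 (1989).
\bibitem{BK} D. Belius and N. Kistler. The subleading order of two dimensional cover times. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BRZ19} D. Belius, J. Rosen and O. Zeitouni. Barrier estimates for a critical Galton--Watson process and the cover time of the binary tree. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
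\bibitem{BRZ20} D. Belius, J. Rosen and O. Zeitouni. Tightness for the cover time of the two dimensional sphere. \emph{Probab. Theory Related Fields} 176 (2020).
\bibitem{CPV} F. Comets, S. Popov and M. Vachkovskaia. Two-dimensional random interlacements and late points for random walks. \emph{Comm. Math. Phys.} 343 (2016).
\bibitem{CHL} A. Cortines, L. Hartung and O. Louidor. The structure of extreme level sets in branching Brownian motion. \emph{Ann. Probab.} 47 (2019).
\bibitem{DDMP} A. Dembo, J. Ding, J. Miller and Y. Peres. Cut-off for lamplighter chains on tori: dimension interpolation and phase transition. arXiv:1312.4522.
\bibitem{DKN} A. Dembo, T. Kumagai and C. Nakamura. Cutoff for lamplighter chains on fractals. arXiv:1711.02788.
\bibitem{DPRZ04} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Cover times for Brownian motion and random walks in two dimensions. \emph{Ann. of Math.} 160 (2004).
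\bibitem{DPRZ06} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni. Late points for random walks in two dimensions. \emph{Ann. Probab.} 34 (2006).
\bibitem{DRZ} A. Dembo, J. Rosen and O. Zeitouni. Limit law for Brownian cover time of the two dimensional torus. arXiv:2610.03555.
\bibitem{DLP} J. Ding, J. R. Lee and Y. Peres. Cover times, blanket times, and majorizing measures. \emph{Ann. of Math.} 175 (2012).
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42 (2014).
\bibitem{EKMRS} N. Eisenbaum, H. Kaspi, M. B. Marcus, J. Rosen and Z. Shi. A Ray--Knight theorem for symmetric Markov processes. \emph{Ann. Probab.} 28 (2000).
\bibitem{GT} M. K. Ganapathy and P. Tetali. A tight bound for the lamplighter problem. arXiv:math/0610345.
\bibitem{HJ} O. H\"aggstr\"om and J. Jonasson. Rates of convergence for lamplighter processes. \emph{Stochastic Process. Appl.} 67 (1997).
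\bibitem{JSW} J. Junnila, E. Saksman and C. Webb. Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29 (2019). arXiv:1808.06838.
\bibitem{KMP} J. Komj\'athy, J. Miller and Y. Peres. Uniform mixing time for random walk on lamplighter graphs. arXiv:1109.4281.
\bibitem{Lac} H. Lacoin. Critical Gaussian multiplicative chaos revisited. arXiv:2209.06683.
\bibitem{LL} G. F. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction}. Cambridge University Press, 2010.
\bibitem{LS} O. Louidor and S. Saglietti. A limit in law for the cover time and last visited vertex of wired planar domains. arXiv:2602.21277.
\bibitem{MP} J. Miller and Y. Peres. Uniformity of the uncovered set of random walk and cutoff for lamplighter chains. \emph{Ann. Probab.} 40 (2012).
\bibitem{PR} Y. Peres and D. Revelle. Mixing times for random walks on finite lamplighter groups. \emph{Electron. J. Probab.} 9 (2004).
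\bibitem{Sht} Yu. M. Shtarkov. Universal sequential coding of single messages. \emph{Problems Inform. Transmission} 23 (1987).
\bibitem{Wong} M. D. Wong. Tail universality of critical Gaussian multiplicative chaos. Preprint, 2019.
\bibitem{Zhou} Y. Zhou. A limit law for the cover time of the two-dimensional discrete torus. arXiv:2610.01852.
\end{thebibliography}

\end{document}
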